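\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sfL}{\mathsf L}
\newcommand{\sfw}{\mathsf w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\mumax}{\mu_{\max}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Strong convergence of explicit permutation matrices]{Strong convergence of explicit permutation matrices\\ and additivity violation of quantum channels}
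\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L54, 81P45, 05C48}
\keywords{strong convergence, explicit construction, permutation representations, free probability, minimum output entropy, spectral gap}

\begin{abstract}
The free probabilistic proofs of additivity violation for minimum output entropy rest on strong convergence of random matrices. In this paper, we write down a sequence of pairs of permutation matrices which, on the orthogonal complement of the constant vector, converges strongly to a pair of free Haar unitaries. The definition involves neither random choices nor a search. This gives an explicit form of the theorems of Haagerup--Thorbj{\o}rnsen and Bordenave--Collins, and answers a question recorded by Magee, by van Handel, and by Lovitz and Wu. As consequences we obtain explicit matrix models of semi-circular and circular systems, explicit quantum channels with the same limiting output sets as the random ones, and explicit finite-area hyperbolic surfaces of growing area whose spectral gaps tend to $1/4$.
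\end{abstract}

\maketitle
\tableofcontents

\section{Motivation from quantum information and main result}

The minimum output entropy of a quantum channel $\Phi$ is $S_{\min}(\Phi)=\min_\rho S(\Phi(\rho))$, where $S$ is the von Neumann entropy and $\rho$ runs over the input states. Building on \cite{HW}, Hastings \cite{Has} showed that a random channel and its complex conjugate can satisfy
\begin{equation}\label{eq:vio}
S_{\min}(\Phi\otimes\bar\Phi)<S_{\min}(\Phi)+S_{\min}(\bar\Phi).
\end{equation}
Free probability later identified the limits of such channels. This was done for Haar-distributed unitary matrices in \cite{BCN,Col}, and for Gaussian matrices by Fukuda, Hasebe and Sato \cite{FHS}. These proofs use randomness only to obtain the following property.

Let $\Gamma$ be the free group on two generators $a,b$, and let $\lambda$ be its left regular representation, so that $\lambda(a),\lambda(b)$ are free Haar unitaries. Finite-dimensional unitary representations $\pi_n$ of $\Gamma$ \emph{converge strongly} to $\lambda$ if their normalized characters converge to $\delta_e$ and
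\begin{equation}\label{eq:strong}
\lim_{n\to\infty}\Big\|\sum_w A_w\otimes\pi_n(w)\Big\|=\Big\|\sum_w A_w\otimes\lambda(w)\Big\|
\end{equation}
for all finitely supported families $(A_w)_{w\in\Gamma}$ of square matrices of a common size. Voiculescu \cite{Voi} asked whether such sequences exist. Haagerup and Thorbj{\o}rnsen \cite{HT} obtained them from Gaussian matrices, Collins and Male \cite{CM} from Haar unitary matrices, and Bordenave and Collins \cite{BC} from random permutations; see also \cite{CGTV}.

The surveys \cite{Mag,vH} pose the problem of finding an explicit example, even among general unitary representations. The closest earlier result is that of O'Donnell and Wu \cite{OW}, whose algorithm finds good permutations by a deterministic search in polynomial time; see also \cite{MOP,WLZ}. Lovitz and Wu \cite{LW} used this algorithm to produce channels satisfying \eqref{eq:vio}, and asked whether the search can be replaced by a formula. Explicit channels satisfying \eqref{eq:vio} have since been found \cite{SG,CLW}, by methods which bypass strong convergence.

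In this paper we solve the problem in its permutation form. For a finite set $X$, let $\ell^2_0(X)$ be the space of functions of mean zero.

\begin{theorem}[Explicit strong convergence]\label{thm:main}
Let $U_a,U_b$ be the permutations of the finite set $X_n$ defined in \eqref{eq:U} below, and let $\pi_n$ be the resulting representation of $\Gamma$ on $\ell^2_0(X_n)$. Then $\pi_n$ converges strongly to $\lambda$.
\end{theorem}

A quantitative version is Theorem \ref{thm:pencil}. The permutations are made from multiplication in $\mathrm{SL}_2(\Z/3^m)$, polynomial maps over finite fields, a standard family of algebraic-geometry codes, and one small reversible gate. The definition fixes some bases and bijections, and the theorem holds for \emph{every} way of fixing them. Thus no candidate is ever tested, which is what we mean by explicit. The sets $X_n$ are very large, and we claim no algorithmic advantage over \cite{OW}.

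Here is the idea of the proof. We divide the edges of a graph of large girth into many sparse colour classes and insert them one class at a time, keeping infinite trees attached in place of the missing edges. Sparsity controls the bulk of the spectrum. It then suffices to show that the gate placed on the new edges sends outlying eigenvectors almost orthogonally to the outlying eigenspace. The gate acts on an abelian register. For most characters of this register it contains pseudo-random phases, and these are enough. The other characters form a sparse set, and an uncertainty principle forces the gate to leave that set. The argument does not cover functions which are constant in one small control register, and these are treated by expansion.

Several ingredients are borrowed. The resolvent induction is in the spirit of \cite{Leh,BSS}, the use of limited independence follows \cite{MOP,OW}, and the control register resembles the constructions in \cite{RVW,BT}. The sources of the lemmas in the appendices are given there.

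Section \ref{sec:free} collects the facts needed about the free limit. The permutations are defined in Section \ref{sec:def}, and strong convergence is proved in Section \ref{sec:proof}. Channels and surfaces are treated in Section \ref{sec:app}.

\section{Free Haar unitaries and linear pencils}\label{sec:free}

\subsection{Reduction to linear pencils}
Write $\sfL=\{a,b,a^{-1},b^{-1}\}$. A \emph{pencil} of size $d$ is an expression
\[
H(\pi)=A_0\otimes1+\sum_{\sigma\in\sfL}A_\sigma\otimes\pi(\sigma),\qquad A_0=A_0^*,\quad A_{\sigma^{-1}}=A_\sigma^*\quad\text{in }M_d(\C).
\]
We denote by $\mumax$ the top of the spectrum. The next lemma is Pisier's linearization \cite{Pis}.

\begin{lemma}\label{lem:lin}
Suppose that the normalized characters of $\pi_n$ converge to $\delta_e$, and that $\limsup_n\mumax(H(\pi_n))\le\mumax(H(\lambda))$ for every pencil. Then $\pi_n$ converges strongly to $\lambda$.
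\end{lemma}

\begin{proof}
Let $\pi$ be a norm ultraproduct of the $\pi_n$, faithfully represented on a Hilbert space. We have $\|T\|=\mumax\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$, so the unital linear map $\lambda(\sigma)\mapsto\pi(\sigma)$, $\sigma\in\sfL$, is completely contractive. By Arveson's theorem it extends to a unital completely positive map on $C^*_r(\Gamma)$. The generators are sent to unitaries and hence lie in the multiplicative domain. So the extension is a $*$-homomorphism, which gives the upper bound in \eqref{eq:strong}. The lower bound follows from the convergence of characters, since the trace of $C_r^*(\Gamma)$ is faithful.
\end{proof}

\subsection{The resolvent on the tree}\label{sec:tree}
Fix a pencil with $\|H(\lambda)\|\le1$, so that all its coefficients are contractions. Let $0<\eps\le1$ and $E=\mumax(H(\lambda))+\eps$, and write
\[
R=(E-H(\lambda))^{-1}=\sum_wR_w\otimes\lambda(w),\qquad \tfrac13\le R\le\tfrac1\eps .
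\]
The coefficients satisfy $R_{w^{-1}}=R_w^*$ and
\begin{equation}\label{eq:res}
(E-A_0)R_w-\sum_{\sigma}A_\sigma^*R_{\sigma w}=\delta_{w,e}.
\end{equation}
Compress $E-H(\lambda)$ to the branch of reduced words whose rightmost letter is $\sigma$. Let $R^{(\sigma)}$ be the $(\sigma,\sigma)$ entry of the inverse of this compression, and put $B_\sigma=A_\sigma^*R^{(\sigma)}A_\sigma\ge0$. If $\sigma w$ is reduced, then solving \eqref{eq:res} on the branch rooted at $\sigma w$ gives $R_{\sigma w}=R^{(\sigma)}A_\sigma R_w$. Hence
\begin{equation}\label{eq:cav}
A_\sigma^*R_{\sigma w}=B_\sigma R_w\quad(\sigma w\text{ reduced}),\qquad R_e^{-1}=E-A_0-\sum_\sigma B_\sigma .
\end{equation}
Together with \eqref{eq:res} at $w=s^{\pm1}$, this shows that for $s\in\{a,b\}$,
\begin{equation}\label{eq:two}
\begin{pmatrix}R_e^{-1}+B_s&-A_s^*\\-A_s&R_e^{-1}+B_{s^{-1}}\end{pmatrix}^{-1}=\begin{pmatrix}R_e&R_s^*\\R_s&R_e\end{pmatrix}.
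\end{equation}

Now let $V_a,V_b$ be partial isometries on a Hilbert space $\cH$. Put $V_{s^{-1}}=V_s^*$, and for a reduced word $w$ let $V_w$ be the corresponding product. Define
\begin{equation}\label{eq:SV}
S(V)=(E-A_0)\otimes1-\sum_\sigma B_\sigma\otimes(1-V_\sigma^*V_\sigma)-\sum_\sigma A_\sigma\otimes V_\sigma .
\end{equation}
The middle sum accounts for infinite branches attached where edges are missing. We write $S(\lambda\otimes V)$ for the same expression in the partial isometries $\lambda(\sigma)\otimes V_\sigma$.

\begin{lemma}\label{lem:partial}
We have $\eps\le S(\lambda\otimes V)\le3$ and $S(\lambda\otimes V)^{-1}=\sum_wR_w\otimes\lambda(w)\otimes V_w$.
\end{lemma}

\begin{proof}
For any two contractions, the function $w\mapsto V_w$ is positive definite on $\Gamma$ \cite{Boz}, so it is the compression of a unitary representation. By Fell's absorption principle, the claimed inverse is then a compression of an operator unitarily equivalent to $R\otimes1$. It therefore lies between $1/3$ and $1/\eps$.

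Apply $S(\lambda\otimes V)$ to the column $w\mapsto R_w\otimes V_w$. At the vertex $w$, a letter $\sigma$ contributes
\[
-B_\sigma R_w\otimes(1-V_\sigma^*V_\sigma)V_w-A_\sigma^*R_{\sigma w}\otimes V_\sigma^*V_{\sigma w}=-A_\sigma^*R_{\sigma w}\otimes V_w .
\]
Indeed, if $\sigma w$ is reduced this follows from \eqref{eq:cav}. Otherwise $V_w=V_\sigma^*V_{\sigma w}$ and the first term vanishes. By \eqref{eq:res} the total is $\delta_{w,e}$. The other columns follow by right translation.
\end{proof}

\section{The permutations}\label{sec:def}

From now on $n$ is larger than an absolute constant, $\eps=1/n$, and $C$ denotes absolute constants. When an object is said to be \emph{fixed}, any choice is allowed, for instance the lexicographically first one. We write $\tr$ for the trace from a finite field to $\F_3$, and $\psi(t)=e^{2\pi it/3}$.

\subsection{Position, colours and control}
Let $G_m=\mathrm{SL}_2(\Z/3^m)$, so that $|G_m|\le3^{3m}$. We map $\Gamma$ to $G_m$ by
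\[
a=\begin{pmatrix}5&0\\0&1/5\end{pmatrix},\qquad b=\begin{pmatrix}1&1\\1&2\end{pmatrix}a\begin{pmatrix}2&-1\\-1&1\end{pmatrix}.
\]
Let $\mathsf e_0$ be the identity, and let $\mathsf e_1,\dots,\mathsf e_4$ be the \emph{elementary matrices} $\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$. Set
\[
J=n^3,\qquad m_0=n^6,\qquad p=3^{n^7},\qquad r=p^7,\qquad \fm=p^{p^9}.
\]
A \emph{colour} is a pair $(v,s)\in G_{m_0}\times\{a,b\}$. Number the colours by $c=1,\dots,M$, and note that $6n^2M\le p$. Define scales
\[
m(c,i)=\fm\,p^{(r+4)c+i}\quad(0\le i\le r+3),\qquad m_*=\fm\,p^{(r+4)(M+1)} .
\]
Consecutive scales have ratio $p$, and all of them lie in $[\fm,\fm^{1.1}]$.

The \emph{position} is an element $x\in G=G_{m_*}$. Its reduction to $G_m$ is denoted by $x[m]$. The \emph{control register} is the group $Z$ of all functions $z:G_{m_0}\times\sfL\to(\Z/5)^J$. Fix a basis $z_1,\dots,z_K$ of $Z$, where $K=4J|G_{m_0}|<p$.

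\subsection{The gate of a colour}\label{sec:gate}
Fix a colour $c$. All objects in this subsection depend on it. Put $N=8\cdot9^{m(c,0)}$, $f_0=m(c,2)$ and $\F=\F_{3^{f_0}}$.

\subsubsection*{The abelian register}
Level $m(c,0)$ of the Garcia--Stichtenoth tower $x_{i+1}^9+x_{i+1}=x_i^9/(x_i^8+1)$ over $\F_{81}$ has genus at most $N/8$. It has $N$ rational places above the $72$ completely split places of $\F_{81}(x_1)$, and one above the pole of $x_1$ \cite{GS}. Evaluate at these $N$ places the functions whose only pole is at the last place, of order at most $N/2$ or at most $3N/4$. This gives codes $\cC_-\subset\cC_+\subset\F_{81}^N$. By the standard bounds for such codes \cite[Chapter 2]{Sti}:
\begin{enumerate}[label=\rm(C\arabic*)]
\item every non-zero word of $\cC_+$ has at least $N/4$ non-zero coordinates;
\item any $N/4$ coordinates of a uniform word of $\cC_-$ are independent and uniform;
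\item $\dim_{\F_3}\cC_+/\cC_-=N$.
\end{enumerate}
Fix an $\F_3$-subspace $\cC$ between $\cC_-$ and $\cC_+$ such that $\dim\cC/\cC_-\ge N/2$ and $f_0$ divides $\dim\cC$. Fix an $\F_3$-linear identification $\cC=\F^\nu$; then $\nu\le4N$. The abelian register is the dual space $Y_c=\operatorname{Hom}(\cC,\F_3)$.

\subsubsection*{The phase step}
Put $m'=m(c,r+3)$ and $k=\lfloor N/(12m')\rfloor$. Fix an injection of the set $G_{m'}$ into $\F_{3^{3m'}}$. Fix an $\F_3$-linear map $\chi\mapsto\mathsf P_\chi$ from $\cC$ onto the polynomials of degree less than $2k$ over this field, which vanishes on $\cC_-$. This is possible because $6km'\le N/2$. The \emph{phase step} $\alpha_c$ adds to $y\in Y_c$ the functional $\chi\mapsto\tr\mathsf P_\chi(x[m'])$.

\subsubsection*{A chain of subspaces}
Define $f_i=f_{i-1}-\lfloor f_{i-1}/p\rfloor$ for $1\le i\le r$. Then
\begin{equation}\label{eq:dims}
f_r\ge\fm^{0.9},\qquad f_{i+p^2}\le e^{-p/2}f_i .
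\end{equation}
To each position $x$ we attach $\F_3$-subspaces $\cC\supset W_0(x)\supset\dots\supset W_r(x)$, each with a linear identification $W_i(x)=\F_{3^{f_i}}$. Fix an injection of $G_{m(c,1)}$ into $\F$, let $t(x)$ be the image of $x[m(c,1)]$, and put
\[
W_0(x)=\F\cdot(1,t(x),\dots,t(x)^{\nu-1}).
\]
For $i\ge1$ let $m=m(c,i+2)$, $\mathbb K=\F_{3^{f_{i-1}}}$ and $\ell=\lceil3m/f_{i-1}\rceil$. Fix a subspace $\Theta\subset\mathbb K$ of dimension $f_{i-1}-f_i$. For $\mathbf b\in\mathbb K^\ell$ consider the $\F_3$-linear map
\begin{equation}\label{eq:lin}
\phi_{\mathbf b}(\theta)=b_0\theta+b_1\theta^3+\dots+b_{\ell-1}\theta^{3^{\ell-1}}\qquad(\theta\in\Theta).
\end{equation}
Fix a linear injection $\F_{3^{f_i}}\to\mathbb K$ whose image $W_{\mathbf b}$ is orthogonal to $\phi_{\mathbf b}(\Theta)$ for the trace form. Fix also an injection of $G_m$ into $\mathbb K^\ell$. Then $W_i(x)$ is the subspace $W_{x[m]}$ of $W_{i-1}(x)=\mathbb K$. It depends only on $x[m(c,i+2)]$.

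\subsubsection*{The lamp step}
The lamp register $\Lambda_c$ consists of variables with values in $\Z/p$. There is one \emph{carrier}, and for each \emph{layer} $l=1,\dots,p^5$ there is one \emph{lamp} for every linear functional on $\F_{3^{f_{lp^2}}}$. The basic gate acts on the carrier $i$, one lamp $j$ and the control register by
\begin{equation}\label{eq:basic}
(i,j,z)\longmapsto\begin{cases}(i+j,\ j+1,\ z+z_i)&\text{if }j=0\text{ and }1\le i\le K,\\(i+j,\ j+1,\ z)&\text{otherwise.}\end{cases}
\end{equation}
Given $x$ and $y\in Y_c$, the \emph{lamp step} $\beta_c$ applies this gate successively for $l=p^5,\dots,2,1$. In layer $l$ it uses the lamp indexed by the restriction of $y$ to $W_{lp^2}(x)$.

The gate of the colour is $g_c=\beta_c\alpha_c$. By \eqref{eq:dims}, $\log_3|\Lambda_c|$ is an integer not exceeding $\sqrt N$. Fix a bijection of $\Lambda_c$ with the dual of an $\F_3$-subspace of $\cC_+$. This makes $\Lambda_c$ an abelian group.

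\subsection{Scrambling and the generators}
Put
\[
\cY=\prod_{c=1}^M(Y_c\times\Lambda_c),\qquad\Omega=G\times\cY,\qquad X_n=\Omega\times Z .
\]
Each of the $2M$ factors of $\cY$ is the dual of a code. If this code has length $N$, then every pair $(i,\xi)\in\{1,\dots,N\}\times\F_{81}$ gives an element $\chi\mapsto\tr(\xi\chi(i))$ of the factor. Let $I$ be the product of these $2M$ sets of pairs, so that $|I|=o(|G|)$. Fix a map $G\to I$ whose fibres differ in size by at most one, and let $\mathbf v(x)\in\cY$ be the element attached to $x$.

For $\mathbf j\in(\Z/5)^J$, let $T_{\mathbf j}$ be the permutation of $\Omega$ which performs
\[
(x,y)\longmapsto\big(x\mathsf e_{j_i},\ y+\mathbf v(x\mathsf e_{j_i})\big)
\]
successively for $i=1,\dots,J$. For $\sigma\in\sfL$ and $s\in\{a,b\}$ define permutations of $X_n$ by
\[
C_\sigma(x,y,z)=\big(T_{z(1,\sigma)}(x,y),\,z\big),\qquad L_s(x,y,z)=\big(sx,\,y,\,z(s^{-1}\cdot,\cdot)\big).
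\]
Let $g_s$ be the permutation which acts as $g_c$ with $c=(x[m_0],s)$. Our generators are
\begin{equation}\label{eq:U}
U_s=C_{s^{-1}}^{-1}\,L_s\,g_s\,C_s,\qquad s\in\{a,b\}.
\end{equation}
We identify permutations with unitary operators on $\ell^2(X_n)$, and write $w\mapsto U_w$ for the action of $\Gamma$.

\subsection{Separation and mixing}

\begin{lemma}[Separation]\label{lem:sep}
Let $w\in\Gamma\setminus\{e\}$, and let $h$ be a product of $\ell$ elementary matrices. If $wxh=x$ for some $x\in G_m$, then $m\le C(|w|+\ell)$.
\end{lemma}

\begin{proof}
The hypothesis gives $\Tr w\equiv\Tr h\pmod{3^m}$, and we may assume that $w$ is cyclically reduced. Modulo $5$, the matrices $5a^{\pm1}$ are the two diagonal matrix units. Hence $5^{|w|}\Tr w$ is congruent modulo $5$ to a product of entries of the two conjugating matrices in the definition of $b$. So it is not divisible by $5$. Thus $5^{|w|}(\Tr w-\Tr h)$ is a non-zero multiple of $3^m$, and its modulus is at most $C^{|w|+\ell}$.
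\end{proof}

Let $\Pi$ be the projection onto the functions which do not depend on $z$. It commutes with $L_s$ and with every $g_c$. Put $\Pi_\sigma=C_\sigma^{-1}\Pi C_\sigma$, and let $\Pi_\sigma^\circ$ be its restriction to $\ell^2_0(X_n)$.

\begin{lemma}[Mixing]\label{lem:mix}
There is an absolute constant $\gamma<1$ such that $\|\Pi^\circ_\sigma\pi_n(w)\Pi^\circ_\sigma\|\le\gamma^J$ for all $\sigma\in\sfL$ and $1\le|w|\le n^2$.
\end{lemma}

\begin{proof}
First, the average of the operators $T_{\mathbf j}$ is $(\mathsf{DA})^J$, where $\mathsf A$ averages the right multiplications by $\mathsf e_0,\dots,\mathsf e_4$, and $\mathsf D$ adds $\mathbf v(x)$. By Selberg's theorem, the Cayley graphs of the groups $G_m$ with respect to the elementary matrices are expanders \cite[Section 4.4]{Lub}. So on $\ell_0^2(G)$ the norm of $\mathsf A$ is at most an absolute constant smaller than $1$.

Decompose $\ell^2(\Omega)$ according to the characters of $\cY$. For a non-trivial character, $\mathsf D$ multiplies by a unimodular function of $x$, whose mean has modulus at most $3/4+o(1)$ by (C1). If $\mathsf A$ nearly preserves the norm of a vector, then the vector is nearly constant, and its image under $\mathsf D$ is not. Hence $\|\mathsf{ADA}\|$ is also bounded away from $1$. We conclude that the average of the $T_{\mathbf j}$, and likewise that of the $T_{\mathbf j}^{-1}$, has norm at most $\gamma^J$ on $\ell^2_0(\Omega)$.

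Next, let $w=\sigma_\ell\cdots\sigma_1$. The permutation $C_\sigma U_wC_\sigma^{-1}$ applies in turn the pairs
\[
C_{\sigma_1}C_\sigma^{-1},\qquad C_{\sigma_{i+1}}C_{\sigma_i^{-1}}^{-1}\quad(1\le i<\ell),\qquad C_\sigma C_{\sigma_\ell^{-1}}^{-1},
\]
separated by factors $(L_sg_s)^{\pm1}$. Only the first and the last pair can cancel, and for $\ell=1$ they cannot both cancel. Delete the pairs which cancel. The separating factors act on $\Omega$ independently of $z$; they shift the cells of $z$ and add to them amounts determined by the point of $\Omega$. By Lemma \ref{lem:sep}, the words $\sigma_i\cdots\sigma_1$ are distinct in $G_{m_0}$. So the remaining factors $C^{\pm1}$ read pairwise different cells of $z$.

Start from a uniform point of $X_n$. Condition on its $\Omega$-component, and on all cells except the one which is read last. The point of $\Omega$ just before the last reading is then determined, while the value read is uniform. Unconditionally, that point is uniform in $\Omega$. The first part of the proof and the Cauchy--Schwarz inequality now give
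\[
|\langle F_1,C_\sigma U_wC_\sigma^{-1}F_2\rangle|\le\gamma^J\|F_1\|\|F_2\|
\]
for all mean-zero functions $F_1,F_2$ which do not depend on $z$.
\end{proof}

\section{Strong convergence}\label{sec:proof}

\begin{theorem}[Bound for pencils]\label{thm:pencil}
There is an absolute constant $n_0$ such that for all $n\ge n_0$ and every pencil of size $d\le3^{n^7}$,
\[
\mumax(H(\pi_n))\le\mumax(H(\lambda))+\frac{63}{n}\|H(\lambda)\| .
\]
\end{theorem}

Theorem \ref{thm:main} follows from this and Lemma \ref{lem:lin}. Indeed, by Lemma \ref{lem:sep}, a given $w\ne e$ has no fixed point in $X_n$ for large $n$, so the normalized characters converge to $\delta_e$. In the rest of the section we assume $\|H(\lambda)\|\le1$ and use the notation of Section \ref{sec:tree}. Identity tensor factors are omitted.

\subsection{Inserting the colours one at a time}
For $v\in G_m$, let $P_v$ be the projection onto the basis vectors with $x[m]=v$. For a colour $c=(v,s)$, let $\cK$ be the range of $P_v(1-\Pi)$. It is invariant under $g_c$. Define isometries on $\cK$ by
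\[
\iota_c^-=C_s^{-1}|_{\cK},\qquad\iota_c^+=C_{s^{-1}}^{-1}L_s|_{\cK},
\]
and put $\iota_c=(\iota_c^-,\iota_c^+):\cK\oplus\cK\to\ell^2(X_n)$. Let $V^{(c)}_s$ be the sum of $\iota_{c'}^+g_{c'}(\iota_{c'}^-)^*$ over the colours $c'\le c$ with letter $s$. These operators are partial isometries, and
\begin{equation}\label{eq:VM}
V_\sigma^{(M)}=U_\sigma(1-\Pi_\sigma)\qquad(\sigma\in\sfL).
\end{equation}
With $\mu=\eps/M$, set
\begin{equation}\label{eq:Sc}
S_c=S(V^{(c)})+15\eps\sum_{c'\le c}\iota_{c'}\iota_{c'}^*+c\mu .
\end{equation}
The last two terms are positive and their sum is at most $61\eps\le1$. We will show by induction that $S_c\ge0$.

Fix $c=(v,s)$, and write $\iota=\iota_c$ and $S=S_{c-1}+\mu$. Let $\tilde S$ be obtained from $S$ by replacing $S(V^{(c-1)})$ with $S(\lambda\otimes V^{(c-1)})$, and put $\tilde\iota=(\delta_e\otimes\iota^-,\,\delta_s\otimes\iota^+)$. By \eqref{eq:cav} and \eqref{eq:SV} we have $-8\le S\le8$. Since $V_s^{(c-1)}\iota^-=0$, Lemma \ref{lem:partial} gives
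\begin{equation}\label{eq:tilde}
\eps\le\tilde S\le8,\qquad\tilde\iota^*\tilde S^{-1}\tilde\iota\le\tilde\iota^*S(\lambda\otimes V^{(c-1)})^{-1}\tilde\iota=R_e .
\end{equation}

\begin{lemma}[Locality]\label{lem:local}
Let $m_0\le m\le m_*$ and $v'\in G_m$. For every polynomial $F$ of degree at most $m/n^4$,
\[
P_{v'}\,\iota^*F(S)\iota\,P_{v'}=P_{v'}\,\tilde\iota^*F(\tilde S)\tilde\iota\,P_{v'} .
\]
In particular, $\iota$ is an isometry.
\end{lemma}

\begin{proof}
Say that an operator has type $(w,\ell)$ if it moves a position $x$ only to positions $wxh$, where $h$ is a product of at most $\ell$ elementary matrices. The terms $V_\sigma$ in $S$ have type $(\sigma,2J)$, and the other terms have type $(e,2J)$. If $D=\deg F$, we therefore have
\[
F(S)=\sum_{|w|\le D}O_w,\qquad F(\tilde S)=\sum_{|w|\le D}\lambda(w)\otimes O_w,
\]
where $O_w$ has type $(w,2JD)$. Put $s_-=e$ and $s_+=s$. For $i,j\in\{+,-\}$, the operator $(\iota^i)^*O_w\iota^j$ has type $(s_i^{-1}ws_j,\,2J(D+1))$. Since $J(D+1)\le2m/n$, Lemma \ref{lem:sep} shows that its compression by $P_{v'}$ vanishes unless $ws_j=s_i$. These are exactly the terms retained by $\tilde\iota$. For the last claim take $F=1$ and $v'=v$.
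\end{proof}

Let $P_{\rm out}$ be the spectral projection of $S$ for $(-\infty,\eps/2)$. The outliers seen from the new edges are described by
\begin{equation}\label{eq:q}
O=R_e^{-1/2}\iota^*P_{\rm out}\,\iota R_e^{-1/2},\qquad q=\mathbf 1_{(\eps\mu,\infty)}(O).
\end{equation}
We need a polynomial majorant of $q$. For $\fm\le m\le m_*$ put $D=\lfloor m/n^4\rfloor$. For $|t|\le8$, let $h_m(t)$ be the probability that a binomial variable with parameters $D$ and $(t+8)/16$ is at most $D(8+3\eps/4)/16$. This is a polynomial in $t$ of degree at most $D$. Define
\[
Q_m=\frac2{\eps\mu}\,R_e^{-1/2}\iota^*h_m(S)\,\iota R_e^{-1/2}.
\]

\begin{lemma}[Outliers are spread out]\label{lem:flat}
We have $q\le Q_m$, and
\begin{equation}\label{eq:flat}
0\le Q_m\le p,\qquad\|P_{v'}Q_mP_{v'}\|\le3^{-m/n^7}\quad(v'\in G_m).
\end{equation}
The bounds \eqref{eq:flat} remain true if the translations of $Y_c$ occurring in the $C_\sigma$ are replaced by arbitrary scalars of modulus one.
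\end{lemma}

\begin{proof}
On $[-8,8]$ we have $0\le h_m\le1$. By Hoeffding's inequality, $h_m\ge1/2$ on $[-8,\eps/2]$ and $h_m\le\exp(-D\eps^2/2048)$ on $[\eps,8]$. Thus $q\le O/(\eps\mu)\le Q_m\le6/(\eps\mu)\le p$. Lemma \ref{lem:local} and \eqref{eq:tilde} bound the compression by $p\exp(-D\eps^2/2048)\le3^{-m/n^7}$. After the replacement, the $C_\sigma$ are still unitary operators of type $(e,J)$, and nothing else about them has been used.
\end{proof}

\subsection{The gate moves the outliers away}
Let $e_{21}$ be the matrix unit which maps the first copy of $\cK$ to the second.

\begin{proposition}\label{prop:key}
For every contraction $A\in M_d(\C)$, the operator $T=A\otimes e_{21}\otimes g_c$ satisfies $\|qTq\|\le\eps/2$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sec:gate} for the colour $c$. The registers of the colours $c'>c$ enter $q$ only through translations, and they do not enter $T$. So we may fix a character of these registers.

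The register $Y_c$ also enters $q$ only through translations. Its Fourier basis is indexed by $\chi\in\cC$, and in this basis $q=\bigoplus_\chi q_\chi$. Each $q_\chi$ acts on a space which contains the position, the control register, the registers of the earlier colours and $\Lambda_c$. The dimension of this space is at most $3^{2\sqrt N}$.

On the summand $\chi$, the phase step acts as
\[
\alpha_\chi=\sum_{v'\in G_{m'}}\xi_{v'}(\chi)P_{v'},\qquad\xi_{v'}(\chi)=\psi(-\tr\mathsf P_\chi(v')).
\]
The lamp step depends on $y\in Y_c$ only through the restriction of $y$ to $W_0(x)$. Let $\cU=\bigcup_xW_0(x)$, so that $|\cU|\le|\F|^2$. Fourier expansion in $y$ shows that $T$ is a sum over $u\in\cU$ of operators which map the summand $\chi$ to the summand $\chi+u$ by $T_u\alpha_\chi$. Here $T_u$ is a contraction which commutes with all $P_{v'}$ and does not depend on $\chi$.

\smallskip
\emph{Step 1: few characters are bad.}
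Let $\cA_0$ be the set of $\chi$ such that $\|q_{\chi+u}T_u\alpha_\chi q_\chi\|>|\F|^{-3}$ for some $u\in\cU$, and let $\cA=\cA_0+\cU$. We claim that
\begin{equation}\label{eq:sparse}
|\cA|\le|\cC|^{1-1/n^8}.
\end{equation}
Write $Q_{m'}=\bigoplus_\chi Q_\chi$ and $\delta=3^{-m'/n^7}$. Since $q_\chi\le Q_\chi$,
\begin{equation}\label{eq:moment}
\|q_{\chi+u}T_u\alpha_\chi q_\chi\|^{2k}\le\Tr\big[(Q_{\chi+u}T_u\alpha_\chi Q_\chi\alpha_\chi^*T_u^*)^k\big].
\end{equation}
On the summand $\chi$, a matrix entry of $C_\sigma$ depends on $\chi$ through a product of $J$ factors, each of which is a function of one coordinate $\chi(i)\in\F_{81}$. So the right-hand side of \eqref{eq:moment} is a sum of terms, each depending on at most $2k$ of the phases $\xi_{v'}(\chi)$ and on at most $4kJ(m'/n^4+1)\le N/4$ coordinates of $\chi$.

Let $\chi$ be uniform in $\cC$. Any $2k$ of the phases are independent and uniform, by polynomial interpolation. They depend only on $\chi$ modulo $\cC_-$, so by (C2) any $N/4$ coordinates of $\chi$ are uniform and independent of them. Hence the expectation of the right-hand side of \eqref{eq:moment} is unchanged if all coordinates and all phases are replaced by independent uniform variables.

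Make this replacement and condition on the coordinates. By Lemma \ref{lem:flat}, the operators $Q_\chi$ and $Q_{\chi+u}$ become operators $Q$ and $Q'$ which still satisfy \eqref{eq:flat}. The trace is now the $2k$-th power of the Schatten $2k$-norm of $\sum_{v'}\xi_{v'}Y_{v'}$, where $Y_{v'}=Q'^{1/2}T_uP_{v'}Q^{1/2}$. We have
\[
\sum_{v'}Y_{v'}^*Y_{v'}\le\delta Q\le\delta p,\qquad\sum_{v'}Y_{v'}Y_{v'}^*\le\delta Q'\le\delta p .
\]
By symmetrization and the non-commutative Khintchine inequality \cite[Section 9.8]{Pis2}, whose constant for this norm is $O(\sqrt k)$, the expectation is at most $3^{2\sqrt N}(Ck\delta p)^k$. Markov's inequality gives
\[
\frac{|\cA|}{|\cC|}\le|\F|^4\,3^{2\sqrt N}\big(Ck\delta p|\F|^6\big)^k\le|\F|^4\,3^{2\sqrt N}\delta^{k/2}\le3^{-4N/n^8}.
\]
Here we used $k\le N\le|\F|$, $m'\ge pf_0$, $km'\ge N/13$ and $f_0\le\sqrt N$. Since $|\cC|\le3^{4N}$, this proves \eqref{eq:sparse}.

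Let $P_{\cA_0}$ and $P_\cA$ be the projections onto the corresponding summands. They commute with $q$, and $TP_{\cA_0}=P_\cA TP_\cA P_{\cA_0}$. Summing over $u$ the contributions of the characters outside $\cA_0$, we obtain
\begin{equation}\label{eq:step1}
\|qTq\|\le|\F|^{-1}+\|qP_\cA TP_\cA q\| .
\end{equation}

\smallskip
\emph{Step 2: the bad set is sparse along the chain of subspaces.}
Let $\Delta=\lfloor|\F|^{1-1/p}\rfloor$. Since $\nu\le4N\le|\F|^{1/p}$, inequality \eqref{eq:sparse} gives $|\cA|<(\Delta/\nu)^\nu$. Lemma \ref{lem:lines} therefore provides sets $\cA_t\subset\cA$, $t\in\F$. For $\chi\in\cA$, call the pair $(x,\chi)$ \emph{regular} if $\chi\in\cA_{t(x)}$ and
\begin{equation}\label{eq:reg}
\cA_{t(x)}\text{ has density at most }3^{-f_i/p}\text{ in }\chi+W_i(x),\qquad0\le i\le r.
\end{equation}
For $i=0$ this condition always holds, by Lemma \ref{lem:lines}. Write $P_\cA=P_{\rm reg}+P_{\rm irr}$ accordingly.

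Fix $\chi\in\cA$. By Lemma \ref{lem:lines}, the relation $\chi\notin\cA_{t(x)}$ holds for fewer than $\nu$ values of $x[m(c,1)]$. Suppose next that \eqref{eq:reg} first fails at some $i\ge1$, and put $m=m(c,i+2)$. The set $\cA_{t(x)}\cap(\chi+W_{i-1}(x))$ is determined by $x[m/p]$, which takes at most $3^{3m/p}$ values. Lemma \ref{lem:shrink} applies to this set, because $\ell\le4\fm^{0.2}$ and $f_{i-1}\ge\fm^{0.9}$. It leaves at most $3^{5f_{i-1}\ell/p}\le3^{20m/p}$ values for $x[m]$. Since $\|P_{v'}q_\chi\|^2\le3^{-m/n^7}$ for $v'\in G_m$, we get
\begin{equation}\label{eq:step2}
\|P_{\rm irr}\,q\|^2\le\nu\,3^{-m(c,1)/n^7}+\sum_{i=1}^r3^{(23/p-1/n^7)\,m(c,i+2)}\le p^{-2}.
\end{equation}

\smallskip
\emph{Step 3: the lamps leave the bad set.}
The projection $P_{\rm reg}$ commutes with the phase step, and it acts trivially on $\Lambda_c$ and $Z$. The lamp step preserves the position $x$, the character of $Z$, and the coset of $\chi$ modulo $W_0(x)$. On $\cK$ the character of $Z$ is non-trivial. For fixed $x$, the regular $\chi$ have density at most $3^{-f_i/p}$ in every coset of $W_i(x)$, by \eqref{eq:reg}. Proposition \ref{prop:lamps} thus gives $\|P_{\rm reg}TP_{\rm reg}\|\le2/p$. Combining this with \eqref{eq:step1} and \eqref{eq:step2}, we find $\|qTq\|\le|\F|^{-1}+4/p\le\eps/2$.
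\end{proof}

\subsection{Proof of Theorem \ref{thm:pencil}}
First, we show that $S_c\ge0$ for all $c$. We have $S_0=R_e^{-1}>0$. Assume that $S_{c-1}\ge0$, so that $\mu\le S\le8$. By \eqref{eq:SV} and \eqref{eq:Sc},
\[
S_c=S+\iota(\mathsf B+15\eps)\iota^*,\qquad\mathsf B=\begin{pmatrix}B_s&-A_s^*\otimes g_c^*\\-A_s\otimes g_c&B_{s^{-1}}\end{pmatrix}.
\]
Put $\mathsf S=(\iota^*S^{-1}\iota)^{-1}$. Then $S\ge\iota\mathsf S\iota^*$, because $S^{-1/2}\iota\mathsf S\iota^*S^{-1/2}$ is a projection. So it is enough to prove that $\mathsf S+\mathsf B\ge-15\eps$.

Consider the polynomial $F(t)=\big(1-(1-t/8)^{n^2}\big)/t+\eps$. On $(0,8]$ it satisfies $0\le F(t)\le1/t+\eps$, and on $[\eps/2,8]$ it satisfies $F(t)\ge1/t$. Hence $S^{-1}\le F(S)+\mu^{-1}P_{\rm out}$. Lemma \ref{lem:local} with $m=m_0$, together with \eqref{eq:tilde}, gives $\iota^*F(S)\iota\le R_e+\eps$. Moreover $R_e^{-1}\le3$ and $O\le\eps\mu+3q$. Therefore
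\[
R_e^{-1/2}\mathsf S^{-1}R_e^{-1/2}\le1+4\eps+3\mu^{-1}q,\qquad\text{and so}\qquad R_e^{1/2}\mathsf SR_e^{1/2}\ge1-q-4\eps .
\]
On the other hand, \eqref{eq:two} shows that
\[
1+R_e^{1/2}\mathsf BR_e^{1/2}=(1+T+T^*)^{-1},\qquad T=A\otimes e_{21}\otimes g_c,\quad A=R_e^{-1/2}R_sR_e^{-1/2}.
\]
The right-hand side of \eqref{eq:two} is a compression of $R$, so $1+T+T^*>0$ and $\|A\|\le1$. By Proposition \ref{prop:key}, $q(1+T+T^*)q\le1+\eps$. This is equivalent to $q\le(1+\eps)(1+T+T^*)^{-1}$, whence
\[
R_e^{1/2}\mathsf BR_e^{1/2}\ge q-\eps-1 .
\]
Adding the two bounds gives $\mathsf S+\mathsf B\ge-5\eps R_e^{-1}\ge-15\eps$. The induction is complete.

It follows that $S(V^{(M)})\ge-61\eps$. By \eqref{eq:SV}, \eqref{eq:VM} and $B_\sigma\ge0$,
\begin{equation}\label{eq:almost}
E-H(U)\ge-61\eps-\sum_\sigma A_\sigma\otimes U_\sigma\Pi_\sigma .
\end{equation}

Finally, let $\varphi$ be a unit eigenvector of $H(\pi_n)$ with eigenvalue $E'\ge E$. Put $h(t)=\big((t+5)/(E+5)\big)^{n^2}$. Since $H(\pi_n)\ge-5$, we have $|\varphi\rangle\langle\varphi|\le h(H(\pi_n))$. Expand $h(H(\pi_n))$ in reduced words. The coefficient of $e$ has norm at most $\|h(H(\lambda))\|\le e^{-n/7}$, and the norms of all coefficients sum to at most $(10/4)^{n^2}$. Lemma \ref{lem:mix} yields
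\[
\|\Pi_\sigma\varphi\|^2\le e^{-n/7}+(10/4)^{n^2}\gamma^{n^3}\le(\eps/4)^2 .
\]
Evaluating \eqref{eq:almost} at $\varphi$, we obtain $E'\le E+62\eps=\mumax(H(\lambda))+63\eps$. \qed

\section{Violation of additivity and optimal spectral gaps}\label{sec:app}

\subsection{Semi-circular systems and quantum channels}
The elements $u_i=b^iab^{-i}$ are free in $\Gamma$, so the matrices $\pi_n(u_i)$ converge strongly to free Haar unitaries. Define a continuous function on the circle by
\[
\varphi(e^{i\theta})=2\cos\vartheta,\qquad\text{where }\vartheta-\sin\vartheta\cos\vartheta=|\theta|,\quad|\theta|\le\pi .
\]
It maps the Haar measure to the semi-circle law. Put $S_i=\varphi(\pi_n(u_i))$. Since $\varphi$ is real and even in $\theta$, these matrices are real symmetric in any real orthonormal basis.

For fixed $k\ge2$, let $X_i=S_i$ for all $i\le k$, or $X_i=(S_i+\sqrt{-1}\,S_{k+i})/\sqrt2$ for all $i\le k$. The rectified channel of \cite{FHS} is
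\[
\Psi_n(\rho)=\sum_{i=1}^kX_iW^{-1/2}\rho\,W^{-1/2}X_i^*,\qquad W=\sum_{i=1}^kX_i^*X_i .
\]

\begin{corollary}[Violation of additivity]
The explicit matrices $X_1,\dots,X_k$ converge strongly to a semi-circular or a circular system, respectively. The output sets of the complementary channels of $\Psi_n$ converge in Hausdorff distance, to the same convex body as for the Gaussian channels of \cite{FHS}. For large fixed $k$,
\[
\limsup_{n\to\infty}S_{\min}(\Psi_n\otimes\bar\Psi_n)<2\lim_{n\to\infty}S_{\min}(\Psi_n).
\]
In the semi-circular case, $\bar\Psi_n=\Psi_n$.
\end{corollary}

\begin{proof}
Strong convergence is preserved by continuous functional calculus, which proves the first claim. In particular the spectrum of $W$ converges to $[(\sqrt k-1)^2,(\sqrt k+1)^2]$, so $\Psi_n$ is defined for large $n$. At a Hermitian matrix $(a_{ij})$, the support function of the complementary output set equals
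\[
\mumax\Big(W^{-1/2}\sum_{i,j}a_{ij}X_i^*X_j\,W^{-1/2}\Big).
\]
Its limit is the same for every strongly convergent model. This gives the convergence of the output sets, and hence of $S_{\min}(\Psi_n)$. By \cite[Section 4.2]{FHS}, the limit is at least $\log k-9k/(\sqrt k-1)^4$. The Bell state estimate used there needs no randomness, and gives $S_{\min}(\Psi_n\otimes\bar\Psi_n)\le2\log k-(\log k)/k+2/k$.
\end{proof}

In the same way, the permutations $U_{u_i}$ can replace the output of the search in the construction of Lovitz and Wu \cite{LW}.

\subsection{Graphs and hyperbolic surfaces}
By Theorem \ref{thm:main}, the $2k$-regular Schreier graphs of $u_1,\dots,u_k$ on $X_n$ have all non-trivial eigenvalues bounded in modulus by $2\sqrt{2k-1}+o(1)$. In particular $\Gamma$ acts transitively on $X_n$ for large $n$.

Now identify $\Gamma$ with the principal congruence subgroup of level $2$ in $\mathrm{PSL}_2(\Z)$, by sending $a,b$ to $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. Let $\Sigma_n$ be the cover of $\Sigma=\Gamma\backslash\mathbb H$ defined by $X_n$. Hide and Magee \cite{HM} proved the following statement for random covers. The passage from strong convergence to the Laplacian is theirs, and we include a short version of it; compare \cite[Section 3]{Mag}.

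\begin{corollary}[Spectral gap]
For every $\eta>0$ and all large $n$, the Laplacian of $\Sigma_n$ has no spectrum in $(0,\frac14-\eta^2]$.
\end{corollary}

\begin{proof}
The spectrum below $1/4$ is discrete, and it is classical that $\Sigma$ has no eigenvalue in $(0,1/4)$. So a counterexample gives a unit eigensection $F$ of the flat bundle on $\Sigma$ with holonomy $\pi_n$, with eigenvalue $1/4-s^2$ and $s\ge\eta$.

Choose smooth functions on $\Sigma$ with $\phi_0^2+\phi_1^2=1$ and $|\nabla\phi_0|^2+|\nabla\phi_1|^2\le\eta^2/2$, where $\phi_0$ has compact support and $\phi_1$ is supported in the cusps. Hardy's inequality in the cusps gives
\[
\tfrac14\|\phi_1F\|^2\le\|\nabla(\phi_0F)\|^2+\|\nabla(\phi_1F)\|^2\le\tfrac14-\tfrac12\eta^2 .
\]
Thus $\|\phi_0F\|^2\ge2\eta^2$.

Let $K_t$ be integration over balls of radius $t$. Then $K_tF=h_t(s)F$, where $h_t(s)$ is the integral of the spherical function over such a ball. This number increases with $s$, the norm of $K_t$ on $L^2(\mathbb H)$ is $h_t(0)$, and $h_t(\eta)/h_t(0)\to\infty$ as $t\to\infty$. We obtain $\|\phi_0K_t^2\phi_0\|\ge2\eta^2h_t(\eta)^2$. However, $\phi_0K_t^2\phi_0$ is a finite sum $\sum_wA_w\otimes\pi_n(w)$ with compact coefficients independent of $n$. By \eqref{eq:strong} and finite-rank approximation, its norm is at most $h_t(0)^2+o(1)$. For a sufficiently large fixed $t$, this is a contradiction once $n$ is large.
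\end{proof}

\section{Discussions}

The construction is very wasteful. The size of $X_n$ is a fourfold exponential of a power of $n$, while the error in Theorem \ref{thm:pencil} is of order $1/n$. For random permutations the error is a negative power of the size \cite{CGTV}. Much of the loss comes from giving each colour its own range of scales. It would be valuable to find a formula with a comparable rate, or simply a shorter formula.

The method also says nothing about the question, going back to \cite{Voi}, of whether the Ramanujan graphs of Lubotzky, Phillips and Sarnak converge strongly. Our arithmetic inputs are only some uniform spectral gap and some asymptotically good code. Neither has to be optimal, and the sharp constant comes from the resolvent on the tree.

\appendix

\section{Lines and subspaces meeting a sparse set}

The first lemma is the polynomial argument from the solution of the joints problem \cite{KSS,Qui}.

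\begin{lemma}\label{lem:lines}
Let $\F$ be a finite field of characteristic $3$, let $\Delta\ge1$ be an integer, and let $\cA\subset\F^\nu$ satisfy $|\cA|<(\Delta/\nu)^\nu$. Put $u_t=(1,t,\dots,t^{\nu-1})$. There are sets $\cA_t\subset\cA$, $t\in\F$, such that:
\begin{enumerate}[label=\rm(\arabic*)]
\item $\cA_t$ meets every line of direction $u_t$ in at most $\Delta$ points;
\item each point of $\cA$ lies outside $\cA_t$ for fewer than $\nu$ values of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA'\subset\cA$ be non-empty. Call a line \emph{rich} if it has some direction $u_t$ and contains more than $\Delta$ points of $\cA'$. We claim that some point of $\cA'$ lies on fewer than $\nu$ rich lines.

Since $|\cA'|<\binom{\Delta+\nu}{\nu}$, a non-zero polynomial of degree at most $\Delta$ vanishes on $\cA'$. Take one of least degree. Its restriction to a rich line is the zero polynomial. Any $\nu$ of the vectors $u_t$ are linearly independent, so if the claim fails, the gradient vanishes on $\cA'$. By minimality, all partial derivatives are then zero. The polynomial is therefore a cube, which contradicts minimality.

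Remove the points of $\cA$ one at a time, always choosing such a point of the remaining set. Put $\chi\in\cA_t$ if the line $\chi+\F u_t$ is not rich when $\chi$ is removed. Then (2) holds. For (1), consider the point of $\cA_t$ on a given line which is removed first.
\end{proof}

The next lemma uses linearized polynomials, as in the codes of Gabidulin \cite{Gab}.

\begin{lemma}\label{lem:shrink}
Let $\mathbb K=\F_{3^f}$ and $f'=\lfloor f/p\rfloor=\dim\Theta$. Let $\phi_{\mathbf b}$ and $W_{\mathbf b}$, $\mathbf b\in\mathbb K^\ell$, be as in \eqref{eq:lin}, and assume that $2\cdot9^\ell\le3^{f'/p}$. Suppose that $\cS\subset\mathbb K$ has density at most $\rho=3^{-f/p}$. Then, for all but at most $3^{5f\ell/p}$ values of $\mathbf b$, the set $\cS$ has density at most $3^{-(f-f')/p}$ in every coset of $W_{\mathbf b}$.
\end{lemma}

\begin{proof}
Put $\hat\cS(\xi)=|\mathbb K|^{-1}\sum_{\chi\in\cS}\psi(-\tr(\xi\chi))$. Let $\Xi$ consist of $0$ and of all $\xi$ with $|\hat\cS(\xi)|>3^{-f'}\rho$. By Parseval's identity, $|\Xi|\le1+9^{f'}/\rho\le2\cdot3^{3f/p}$.

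Call $\mathbf b$ exceptional if $\phi_{\mathbf b}$ maps $\ell$ linearly independent elements of $\Theta$ into $\Xi$. These elements and their images determine $\mathbf b$, since a non-zero polynomial of the form \eqref{eq:lin} has at most $3^{\ell-1}$ roots. So there are at most $(3^{f'}|\Xi|)^\ell\le3^{5f\ell/p}$ exceptional values.

For any other $\mathbf b$, fewer than $3^\ell$ elements of $\Theta$ are mapped into $\Xi$. By Fourier inversion, the density of $\cS$ in any coset of $\phi_{\mathbf b}(\Theta)^\perp$ is at most
\[
\sum_{\theta\in\Theta}|\hat\cS(\phi_{\mathbf b}(\theta))|\le3^\ell\rho+\rho .
\]
The index of $W_{\mathbf b}$ in $\phi_{\mathbf b}(\Theta)^\perp$ is $|\ker\phi_{\mathbf b}|\le3^\ell$. Hence the density in a coset of $W_{\mathbf b}$ is at most $2\cdot9^\ell\rho\le3^{-(f-f')/p}$.
\end{proof}

\section{An uncertainty principle for the lamps}

Fix a non-trivial character of $Z$. The gate \eqref{eq:basic} then acts on the carrier and one lamp by
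\[
\sfw|i,j\rangle=\omega(i,j)\,|i+j,j+1\rangle .
\]
Here $\omega(i,j)=1$ for $j\ne0$, $\omega(0,0)=1$, and $\omega(i_0,0)$ is a primitive fifth root of unity for some $i_0$. We write $\Tr_2$ for the partial trace over the lamp.

\begin{lemma}\label{lem:mean}
For every state $\rho$ of the lamp, $\|\Tr_2[\sfw(1\otimes\rho)]\|\le\tau:=1-1/(Cp^4)$.
\end{lemma}

\begin{proof}
By convexity we may take $\rho=|\varphi\rangle\langle\varphi|$. It is enough to show that $\kappa=\|\sfw(\eta\otimes\varphi)-\xi\otimes\varphi\|\ge1/(Cp^2)$ for all unit vectors $\xi,\eta$. Suppose that $p^2\kappa$ is smaller than a suitable absolute constant. For all $i,j$,
\[
|\omega(i,j)\eta_i\varphi_j-\xi_{i+j}\varphi_{j+1}|\le\kappa,\qquad\big||\varphi_j|-|\varphi_{j+1}|\big|\le\kappa .
\]
The second inequality is obtained by taking the norm over $i$. It implies that all $|\varphi_j|\ge1/(2\sqrt p)$. The first then gives $\big||\eta_i|-|\xi_{i+j}|\big|\le4\kappa\sqrt p$, so all $|\eta_i|$ and $|\xi_i|$ are at least $1/(2\sqrt p)$ as well. Consequently
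\[
\Big|\omega(i,j)\frac{\eta_i\varphi_j}{\xi_{i+j}\varphi_{j+1}}-1\Big|\le4p\kappa .
\]
Multiply the ratios along the line $i=j+i'$. Since $p$ is odd, this gives
\[
\omega(i',0)\prod_i\eta_i\Big/\prod_i\xi_i=1+O(p^2\kappa).
\]
The cases $i'=0$ and $i'=i_0$ contradict each other.
\end{proof}

The next lemma extracts randomness from an arbitrary state of the lamps. Measuring the small systems one after another is a device from product-state approximations \cite{BH}, and the comparison with independent signs is the one behind Hoeffding's inequality.

\begin{lemma}\label{lem:measure}
Let $\cH$ have finite dimension, and let $\Psi_1,\dots,\Psi_h:M_p(\C)\to B(\cH)$ be linear maps. Assume that for every contraction $A$,
\[
\sum_v\Psi_v(A)^*\Psi_v(A)\le\delta,\qquad\sum_v\Psi_v(A)\Psi_v(A)^*\le\delta .
\]
Let $Y=\sum_v(\Psi_v\otimes\mathrm{id})(\sfw)$ on $\cH\otimes(\C^p)^{\otimes h}$, where the $v$-th term acts on the $v$-th lamp. Then
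\[
\|Y\|\le\tau\max_{\|A_v\|\le1}\Big\|\sum_v\Psi_v(A_v)\Big\|+Cp^3\sqrt{\delta\log(2\dim\cH)} .
\]
\end{lemma}

\begin{proof}
For an operator $B$ write $B^\sharp=\left(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right)$. For a unit vector $\varphi\in\C^p$ put
\[
\hat\sfw(\varphi)=(p+1)\Tr_2\big[\sfw(1\otimes|\varphi\rangle\langle\varphi|)\big]-\Tr_2\sfw .
\]
Then $\|\hat\sfw(\varphi)\|\le2p+1$ and $\sfw=\int\hat\sfw(\varphi)\otimes p|\varphi\rangle\langle\varphi|\,d\varphi$, where $d\varphi$ is the uniform probability measure.

Take a top eigenvector of $Y^\sharp$, and measure each lamp with the POVM $p|\varphi\rangle\langle\varphi|\,d\varphi$. For the outcomes $\varphi_1,\dots,\varphi_h$, the integral formula gives
\[
\|Y\|\le\E\,\mumax\Big(\sum_v\Psi_v(\hat\sfw(\varphi_v))^\sharp\Big).
\]
Given the earlier outcomes, lamp $v$ is in some state $\rho_v$. The conditional mean of $\hat\sfw(\varphi_v)$ is $\Tr_2[\sfw(1\otimes\rho_v)]$, and its norm is at most $\tau$ by Lemma \ref{lem:mean}. The conditional means thus contribute at most the first term of the bound.

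Expand the remaining martingale differences in the real basis of $M_p(\C)$ formed by the matrix units and their multiples by $\sqrt{-1}$. For each of these $2p^2$ matrices $A$, we get real martingale differences $\xi_v$ with $|\xi_v|\le3p$. Let $\epsilon_v$ be independent uniform signs. The expectation of a convex function of $(\xi_1,\dots,\xi_h)$ does not decrease when $\xi_h,\xi_{h-1},\dots,\xi_1$ are replaced in turn by $3p\epsilon_h,\dots,3p\epsilon_1$. Hence
\[
\E\,\mumax\Big(\sum_v\xi_v\Psi_v(A)^\sharp\Big)\le3p\,\E\,\mumax\Big(\sum_v\epsilon_v\Psi_v(A)^\sharp\Big)\le3p\sqrt{2\delta\log(2\dim\cH)} .
\]
The last step is the bound for matrix Rademacher series \cite[Theorem 4.6.1]{Tro}. Summing over $A$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:lamps}
Fix a colour $c$, a position $x$ and a non-trivial character of $Z$. Let $\cS$ be contained in a coset of $W_0(x)$, and suppose that it has density at most $3^{-f_i/p}$ in every coset of $W_i(x)$, for all $i\le r$. Let $P$ be the projection onto the span of the Fourier basis vectors of $\ell^2(Y_c)$ indexed by $\cS$. Then $\|P\beta_cP\|\le2/p$.
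\end{proposition}

\begin{proof}
Work on the $3^{f_0}$-dimensional space spanned by the given coset. On this space the shifts $\chi\mapsto\chi+u$, $u\in W_0(x)$, have one-dimensional joint eigenspaces. Denote the corresponding projections by $E_y$, where $y$ runs over the functionals on $W_0(x)$. Then
\[
\beta_c=\sum_yE_y\otimes\sfw_{1,y}\sfw_{2,y}\cdots\sfw_{p^5,y},
\]
where $\sfw_{l,y}$ acts on the carrier and on the lamp of layer $l$ selected by $y$. Define
\[
\Phi_l=\max\Big\|\sum_yPE_yP\otimes A_y\,\sfw_{l,y}\cdots\sfw_{p^5,y}\Big\|,
\]
with the maximum over all families of contractions $A_y$ on the carrier. We have $\Phi_{p^5+1}\le1$ and $\|P\beta_cP\|\le\Phi_1$.

Fix $l$, and put $i=lp^2$ and $\delta=3^{-f_i/p}$. For a functional $v$ on $W_i(x)$, let $E^v$ be the sum of the $E_y$ over all $y$ extending $v$. The projection $E^v$ is block diagonal with respect to the cosets of $W_i(x)$. Each block projects onto a single vector whose entries have equal modulus. The density assumption therefore gives $\|E^vPE^v\|\le\delta$.

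Given a family $(A_y)$, put
\[
\Psi_v(A)=\sum_{y\text{ extends }v}PE_yP\otimes A_yA\,\sfw_{l+1,y}\cdots\sfw_{p^5,y}.
\]
For a contraction $A$, both $\Psi_v(A)^*\Psi_v(A)$ and $\Psi_v(A)\Psi_v(A)^*$ are at most $\delta PE^vP$. So the hypothesis of Lemma \ref{lem:measure} holds. The space $\cH$ involves only the coset, the carrier and the layers after $l$. By \eqref{eq:dims},
\[
\log(2\dim\cH)\le C\big(f_0+p^6\,3^{e^{-p/2}f_i}\big)\le\delta^{-1/2}.
\]
Lemma \ref{lem:measure} gives $\Phi_l\le\tau\Phi_{l+1}+Cp^3\delta^{1/4}\le\tau\Phi_{l+1}+p^{-6}$. Iterating, we obtain $\Phi_1\le\tau^{p^5}+p^{-1}\le2/p$.
\end{proof}

\end{document}
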